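# Cantorval spectra of multidimensional Sturm Hamiltonians with eventually periodic frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture that the spectrum of the square Fibonacci Hamiltonian is a Cantorval at intermediate couplings. The result holds for every eventually periodic frequency and in every dimension $N\ge2$, for all but countably many couplings in an interval. The main tool is a criterion, in terms of two periodic orbits, for a sum of any number of Cantor sets coming from area-preserving horseshoes to contain intervals.

## 1. Introduction

For an irrational frequency $\alpha\in(0,1)$, a coupling $\lambda>0$ and a phase $\theta$, the *Sturm Hamiltonian* acts on $\ell^2(\mathbb Z)$ by
$$(H_{\alpha,\lambda,\theta}\psi)_n=\psi_{n+1}+\psi_{n-1}+\lambda\mathbf 1_{[1-\alpha,1)}(n\alpha+\theta\bmod 1)\psi_n .$$
Its spectrum $\Sigma_{\alpha,\lambda}$ is a Cantor set of measure zero and does not depend on $\theta$ [BIST]. Put $D(\alpha,\lambda)=\dim_H\Sigma_{\alpha,\lambda}$. Let $\mathcal{EP}$ be the set of frequencies whose continued fraction is eventually periodic.

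Adding $N$ such operators, one in each coordinate direction, gives the standard separable model of a quasicrystal on $\mathbb Z^N$. Its spectrum is $\Sigma_{\alpha_1,\lambda_1}+\dots+\Sigma_{\alpha_N,\lambda_N}$, written $\Sigma^{(N)}_{\alpha,\lambda}$ when the summands coincide. The case $N=2$, $\alpha=(\sqrt5-1)/2$ is the *square Fibonacci Hamiltonian*.

A *gap* of a compact subset of $\mathbb R$ is a component of its complement, bounded or not. A nonempty compact set is a *Cantorval* if it is the closure of its interior and every endpoint of a gap is a limit of other gaps. Its boundary is then a Cantor set, and none of its components is isolated. These are the M-Cantorvals of [MO].

### 1.1. Background and previous results

The one-dimensional dimension theory was completed in [DGY] for the golden mean. It was extended in [CY] to $\alpha\in\mathcal{EP}$ at large coupling. Much less is known about the sums.

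**Theorem A** ([DG11, Ye, DG18]). *Let $\alpha=(\sqrt5-1)/2$.*

*(i) $\Sigma^{(2)}_{\alpha,\lambda}$ is an interval for small $\lambda$ and a Cantor set of measure zero for large $\lambda$.*

*(ii) Its dimension is $\min\{1,2D(\alpha,\lambda)\}$ for all but countably many $\lambda$.*

*(iii) $\Sigma_{\alpha,\lambda_1}+\Sigma_{\alpha,\lambda_2}$ has positive measure for almost every pair with $D(\alpha,\lambda_1)+D(\alpha,\lambda_2)>1$.*

It has been conjectured that a Cantorval appears between the two regimes in (i); see [BGM] and the survey [DEG]. Spectra containing both an interval and a Cantor piece were found for related models in [FTY].

Moreira and Yoccoz [MY] proved that a *generic* pair of regular Cantor sets of total dimension above one has intervals in its sum. Moreira and Morales [MM] showed that Cantorvals are typical when the total dimension is slightly above one. These results rely on perturbations that are unavailable in a given family of operators. Explicit nonlinearity conditions are known to give absolutely continuous convolutions [AHW], but absolute continuity does not produce intervals.

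### 1.2. Main results

For $\alpha\in\mathcal{EP}$, the function $D(\alpha,\cdot)$ is continuous [Ca], tends to $1$ at $0$ [Me], and tends to $0$ at $\infty$ [CY]. So
$$\lambda_c=\lambda_c(\alpha,N):=\min\{\lambda>0:ND(\alpha,\lambda)=1\}$$
is well defined for $N\ge2$.

**Theorem 1.1.** *Let $\alpha\in\mathcal{EP}$ and $N\ge2$. There is $\lambda_0\in(0,\lambda_c)$ such that $\Sigma^{(N)}_{\alpha,\lambda}$ is a Cantorval for all but countably many $\lambda\in(\lambda_0,\lambda_c)$.*

**Theorem 1.2.** *There are discrete sets $\mathcal E_\alpha\subset(0,\infty)$, $\alpha\in\mathcal{EP}$, with the following property. Let $\alpha_i\in\mathcal{EP}$, $\lambda_i>0$ and $\Sigma=\sum_{i=1}^N\Sigma_{\alpha_i,\lambda_i}$.*

*(i) If $\sum D(\alpha_i,\lambda_i)>1$ and $\lambda_i\notin\mathcal E_{\alpha_i}$ for all $i$, then $\Sigma$ is the closure of its interior.*

*(ii) If $\sum D(\alpha_i,\lambda_i)\le1$, then $\Sigma$ is a Cantor set of measure zero.*

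Both rest on the next theorem, whose terms are defined in Sect. 2.1.

**Theorem 1.3.** *Let $K_1,\dots,K_N$ be slices of analytic area-preserving horseshoes, of dimensions $d_1,\dots,d_N$.*

*(i) If the horseshoes are twisted and $\sum d_i>1$, then $\sum K_i$ is the closure of its interior.*

*(ii) If they are non-lattice and $\sum d_i\le1$, then $\sum K_i$ has measure zero.*

**Remark 1.4.**

1. Theorem 1.1 settles the Cantorval conjecture. It also covers the cubic Fibonacci Hamiltonian.
2. Theorem 1.3(i) needs no perturbation of the sets, and it applies even when every proper partial sum has dimension below one.
3. We do not know whether the exceptional sets are empty, and we do not determine the optimal $\lambda_0$.

### 1.3. Ideas of the proof

We construct measures on the $K_i$ whose convolution has a continuous density. To estimate the convolution at a high frequency, we follow the small boxes of $\prod K_i$ that meet a hyperplane $\sum x_i=t$. Boxes that this frequency cannot distinguish are merged. There are exponentially many boxes and few final states, so boxes of different shapes must merge often. Their relative phase is nonconstant along the hyperplane, which causes cancellation.

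The bookkeeping by damped majorants is modelled on Dolgopyat's method [Do], and we use limit geometries as in [MY]. The phases are governed by the Anosov cocycle [HK], through a version of the templates of Tsujii and Zhang [TZ]. Leclerc [Le] used these tools to prove Fourier decay for the weakly coupled Fibonacci Hamiltonian. As in [MM], the gaps come from being close to the critical dimension.

Sect. 2 treats horseshoes, and Sect. 3 proves Theorem 1.3 from a cancellation estimate. Sect. 4 verifies its hypotheses for trace maps, and Sect. 5 proves Theorems 1.1 and 1.2. The cancellation estimate is proved in Sect. 6, and Appendix A contains a distortion estimate.

**Notations.** $A\lesssim B$ means $A\le CB$, and $A\asymp B$ means $A\lesssim B\lesssim A$. A map is $C^{1+}$ if its derivative is Hölder. Proofs of claims are enclosed in $\lhd$ and $\rhd$.

## 2. Relevant facts about area-preserving horseshoes

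### 2.1. Slices and twist

Let $f$ be a real-analytic surface diffeomorphism preserving an analytic area form $\omega$, and fix an analytic metric. A *horseshoe* $\Lambda$ is a transitive, locally maximal hyperbolic Cantor set. We use the standard theory in [PT]: Markov partitions into small disjoint rectangles, bounded distortion, and $C^{1+}$ extensions of the stable and unstable line fields and holonomies.

For $z\in\Lambda$, let $\gamma_z:\mathbb R\to W^u(z)$ be the *affine parametrization*:
$$\gamma_z(0)=z,\qquad|\gamma_z'(0)|=1,\qquad f^n\gamma_z(x)=\gamma_{f^nz}(\mu_n(z)x)\quad(n\in\mathbb Z).$$
Two such parametrizations of one leaf differ by an affine map. A *slice* is the image of $\gamma_z^{-1}(W^u_{loc}(z)\cap\mathcal R(z))$ under a $C^{1+}$ diffeomorphism, where $\mathcal R(z)\subset\Lambda$ is the rectangle containing $z$. All slices are Ahlfors regular of the same dimension $d\in(0,1)$.

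If $f^np=p$, Moser's theorem [Mo] gives analytic coordinates at $p$ in which $\omega=dx\wedge dy$ and
$$f^n(x,y)=\big(x\varphi(xy),\,y/\varphi(xy)\big),\qquad|\varphi(0)|>1.\tag{2.1}$$
Put $\chi(p)=\log|\varphi(0)|$ and $\tau(p)=\varphi'(0)/\varphi(0)$.

**Definition 2.1.** $\Lambda$ is *twisted* if $\tau/\chi$ takes at least two values on periodic points. It is *non-lattice* if the numbers $\chi(p)$ generate a dense subgroup of $\mathbb R$.

Fix a rectangle $\mathcal R\cong Y\times\Omega$. Here $Y$ is a stable fibre, identified with a subset of $\mathbb R$ by arclength, and $\Omega$ is an unstable fibre. Let $k_y(w)\in[-1,1]$ be the $\gamma_y$-coordinate of the point $(y,w)$.

A *loop* $r$ is an admissible word leading from $\mathcal R$ back to $\mathcal R$. It determines a periodic point, hence numbers $\chi(r)$ and $\tau(r)$. It also determines contractions $w\mapsto rw$ of $\Omega$ and $y\mapsto yr$ of $Y$, with
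$$k_y(rw)=t(y,r)+\rho(y,r)k_{yr}(w),\qquad|\rho(y,r)|\asymp e^{-\chi(r)}\asymp\frac{|y'r-yr|}{|y'-y|}.\tag{2.2}$$
The last relation uses area preservation. We also have *bounded overlap*: among loops with $e^{-\chi(r)}\asymp s$, an interval of length $s$ meets $O(1)$ of the sets $k_y(r\Omega)$ and $O(1)$ of the sets $Yr$.

### 2.2. The first variation of the slices

Fix three points $w^1,w^2,w^3\in\Omega$. Let $P_{y'y}$ be the polynomial of degree at most two that sends $k_y(w^l)$ to $k_{y'}(w^l)$ for $l=1,2,3$.

**Lemma 2.2.** *There is a Hölder function $a$ on $\Lambda$ whose sum over each periodic orbit is $\tau$. Let $S(w,j)$ be its Birkhoff sum along the orbit of $w$, stopped when the expansion reaches $e^j$. There are functions $V_y$, uniformly bounded in $C^1(\mathbb R)$, and numbers $e(y)$ with $|e(y)|\asymp1$, such that:*

*(i) $|V_y'(x)-V_y'(x')|\lesssim|x-x'|\log(2+|x-x'|^{-1})$.*

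*(ii) If $j\ge0$ and $x,x'$ are within $e^{-j}$ of $k_y(w)$, then*
$$V_y'(x)-V_y'(x')=e(y)S(w,j)(x-x')+O(e^{-j}).$$

*(iii) With $\eta=y'-y$, the coefficients of $P_{y'y}-\mathrm{id}$ are $O(|\eta|^{0.55})$, and*
$$k_{y'}=P_{y'y}(k_y)+\eta V_y(k_y)+O(|\eta|^{1.1}).$$

*Proof.* Let $\nu_z(x)$ be the normal vector to $\gamma_z$ with $\omega(\gamma_z',\nu_z)=1$. Say that $\nu_z+V\gamma_z'$ has *slope* $V$. Since $f$ preserves $\omega$, it sends slope $V$ at $\gamma_z(x)$ to slope $\mu_1(z)^2(V-B_z(x))$, with $B_z$ analytic. Put $v_n(x)=\mu_n(z)^{-2}B_{f^nz}(\mu_n(z)x)$. The slope $W$ of any invariant line field satisfies
$$W_z(x)=\sum_{0\le n<m}v_n(x)+\mu_m(z)^{-2}W_{f^mz}(\mu_m(z)x).\tag{2.3}$$

An affine change of parameter multiplies slopes by the square of its ratio, so we may move the base point along a leaf. Thus, if $z'\in\Lambda\cap W^u_{loc}(z)$ and $f^n\gamma_z(x)$ is at bounded leafwise distance from $f^nz'$, then
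$$|v_n^{(i)}(x)|\lesssim|\mu_n(z')|^{i-2},\qquad0\le i\le3.\tag{2.4}$$
In particular, $E^s$ has slope $\sum_{n\ge0}v_n$.

Set $a(z)=-B_z''(0)/2$, which is Hölder by (A.1) in the appendix. On a leaf of period $m$, replacing $\nu_z$ by another transversal field changes $\sum_{n<m}v_n$ by a function $U(x)-\mu_m^{-2}U(\mu_mx)$. This has zero second derivative at $0$. For the field $\partial_y$ of (2.1), the sum equals $-\tau x^2$. So $a$ has the required periodic sums.

Now take $z=y$. For $n\ge0$, define $\tilde v_n$ like $v_n$, after multiplying $B$ by a uniformly smooth leafwise cutoff that equals $1$ near $\Lambda$ and is supported at small leafwise distance from $\Lambda$. For $n<0$, let $\tilde v_n$ be $v_n$ minus its quadratic Taylor polynomial at $0$. Let $e_0(y)$ be the value of $\omega$ on $\gamma_y'(0)$ and the unit stable vector. We obtain $V_y$ from $e_0(y)\sum_{n\in\mathbb Z}\tilde v_n$ by subtracting the quadratic interpolant at the points $k_y(w^l)$ and cutting off outside $[-2,2]$.

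By (2.4), the terms with $n<0$ have a sum bounded in $C^3$. For $n\ge0$, the derivative $\tilde v_n'$ is exponentially small and $\tilde v_n''$ is bounded. This gives (i).

For (ii), let $z'=(y,w)$ and choose $m$ with $|\mu_m(z')|\asymp e^j$. The terms with $n\ge m$ contribute $O(e^{-j})$ to $V_y'$. For $0\le n<m$, we have $\tilde v_n''=-2a(f^nz')+O(|\mu_n(z')|e^{-j})$ on the interval in question. Summing gives (ii) with $e=-2e_0$. Part (iii) is proved in Appendix A. ∎

### 2.3. Subsystems with prescribed twist

For a finite alphabet $\mathcal A$ of loops of equal length, we give $\mathcal A^{\mathbb N}\subset\Omega$ the uniform Bernoulli measure $\mathfrak m$.

**Lemma 2.3.** *Let $\Lambda_1,\dots,\Lambda_N$ be twisted, and let $\varepsilon>0$, $b\ge2$, $T>0$. There are alphabets $\mathcal A_i$ such that, for all words $r$ and sequences $w_i$ in these alphabets:*

*(i) $e^{-(d_i+\varepsilon/N)\chi(r)}\lesssim\mathfrak m_i(r)\lesssim e^{-(d_i-\varepsilon/N)\chi(r)}$.*

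*(ii) $|S_i(w_i,j)-S_i(w_i,j')|\ge C^{-1}|j-j'|-C$.*

*(iii) If $i\ne i'$, $c_0\in\mathbb R$, $\max(|c_1|,|c_2|)=1$ and $j,j'\ge0$, then*
$$|c_0+c_1S_i(w_i,j+l\log b)+c_2S_{i'}(w_{i'},j'+l\log b)|\le T$$
*holds for at most $\varepsilon n/N+C$ integers $l\in[0,n]$.*

*Proof.* Take $J$ large, put $k=J^2$, and then take $m$ large. We first work in one horseshoe.

There are $\asymp e^{dm}$ loops with $\chi=m+O(1)$. By pigeonholing, a family $\mathcal G$ of $\gtrsim e^{dm}/m^2$ of them have equal length and satisfy $\tau=\sigma m+O(1)$ for a common $\sigma$. By twistedness, one of two fixed periodic orbits has a ratio $\sigma'=\tau/\chi$ with $|\sigma'-\sigma|\ge\Delta_0$, where $\Delta_0>0$ depends only on the horseshoes. Following that orbit gives a loop $g$ with $\chi=m+O(1)$ and $\tau=\sigma'm+O(1)$.

A *block of type $h$* consists of $k-h$ members of $\mathcal G$ followed by $g^h$. Put $\sigma_h=\sigma+h(\sigma'-\sigma)/k$ and $\Delta=\Delta_0/k$. Choose $J$ consecutive types in $[1,4J]$ for which the $\sigma_h$ have a common sign and modulus at least $\Delta$. A letter of $\mathcal A_i$ consists of $n_i$ blocks of each type, in order, where $1\ll n_1\ll\dots\ll n_N$.

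For each letter, $(\log\#\mathcal A_i)/\chi=d_i+O(1/J+m^{-1}\log m)$. This gives (i). Call the range of scales occupied by a run of $n_i$ blocks of one type a *stretch*. On a stretch of type $h$,
$$S(j)-S(j')=(\sigma_h+O(1/m))(j-j')+O(km),$$
and the last error is absent between block boundaries. This gives (ii).

For (iii), each pair of types $(h,h')$ occupies a proportion at most $2/J^2$ of a long range of scales. At most $J$ pairs satisfy $|c_1\sigma^{(i)}_h+c_2\sigma^{(i')}_{h'}|<\Delta/2$. On an intersection of stretches of any other pair of types, the inequality in (iii) confines the scale to an interval of length $O((T+km)/\Delta)$. When $n_1$ is large, this length and $\log b$ are negligible compared with the stretches. ∎

## 3. Sums of slices

### 3.1. Total dimension above one

Take alphabets as in Lemma 2.3, and let $\rho_*$ be the infimum of $|\rho(y,r)|$ over all letters $r$ and all $y$. For $I\subset\{1,\dots,N\}$, put $d_I=\sum_Id_i$ and $\mathfrak m=\prod_I\mathfrak m_i$. A *configuration* is a tuple $z=(t,(\rho_i,y_i)_{i\in I})$ with $t\in\mathbb R$ and $\rho_*\le|\rho_i|\le1$. Put
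$$u^z(w)=(\rho_ik_{y_i}(w_i))_{i\in I},\qquad\Phi_z(w)=t+\sum_Iu_i^z(w).$$

Given a small $s$, cut each factor into the cylinders of the shortest words $r_i$ with $|\rho_i\rho(y_i,r_i)|\le s$. By (2.2), each tuple $r=(r_i)$ gives a configuration $zr$, called a *child at scale $s$*, with
$$\Phi_z(rw)=s\Phi_{zr}(w),\quad u^z(rw)=\mathrm{const}+su^{zr}(w),\quad s^{d_I+\varepsilon}\lesssim\mathfrak m(r)\lesssim s^{d_I-\varepsilon}.\tag{3.1}$$
Define
$$M(s)=\sup_z\mathfrak m\{|\Phi_z|\le s\},\qquad\beta_I=\liminf_{s\to0}\frac{\log M(s)}{\log s}\le1.$$

Call $I$ *$\vartheta$-thin* if, for all small $s$, the set
$$\Big\{x\in\prod_Ik_{y_i}(\mathcal A_i^{\mathbb N}):\ \big|t+\sum a_ix_i\big|\le s\Big\}$$
is covered by $s^{-\vartheta}$ balls of radius $s$. This is required uniformly in $t$ and $y$, and for $a_i$ in compact subsets of $\mathbb R\setminus\{0\}$. Singletons are $\vartheta$-thin for every $\vartheta>0$.

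**Proposition 3.1.** *Given $\varepsilon$, one can choose $b$ and $T$ in Lemma 2.3 so that the following holds. Let $|I|\ge2$ and $\vartheta\ge\varepsilon$. Suppose that all nonempty proper subsets of $I$ are $\vartheta$-thin and that $\beta_I<d_I-10\vartheta$. Then $\beta_I=1$, and the laws of the $\Phi_z$ have uniformly Hölder densities.*

The proof occupies Sect. 6.

*Proof of Theorem 1.3(i).* Every nonempty open piece of a slice contains a set $g(k_y(\Omega))$ with $g$ a $C^{1+}$ diffeomorphism. So it suffices to find an interval in a sum of such sets. After discarding summands, we may assume that $d_I\le1$ for every proper subset $I$. Choose $\varepsilon$ with $12^N\varepsilon<\sum d_i-1$.

Suppose that $d_I\le1$ and that the proper subsets of $I$ are $\vartheta$-thin. Proposition 3.1 then forces $\beta_I\ge d_I-10\vartheta$. Dividing $M(Cs)$ by the lower bound for $\mathfrak m(r)$ in (3.1) shows that $I$ is $12\vartheta$-thin. Here general coefficients $a_i$ are handled by cutting into boundedly many rescaled configurations. By induction on $|I|$, the proposition applies to the full index set.

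Let $F$ be the distribution function of $\sum g_i(k_{y_i}(w_i))$, and put $m(s)=\sup_x(F(x+s)-F(x))/s$. Cut into cylinders of size $\asymp s$ and replace each $g_i$ by an affine map on each cylinder. This moves points by $O(s^{1+\varsigma})$ for some $\varsigma>0$. By the proposition, the new distribution function $F_s$ satisfies, for some $c>0$,
$$|F_s'|\lesssim m(s),\qquad|F_s'(x)-F_s'(x')|\lesssim m(s)\Big(\frac{|x-x'|}{s}\Big)^c,\qquad|F-F_s|\lesssim m(s)s^{1+\varsigma}.$$
Hence $m(s^{1+\varsigma})\lesssim m(s)$, which gives $m(s)\le s^{-o(1)}$. Taking $h=s^{1+\varsigma/2}$, we get $|F(x+h)-2F(x)+F(x-h)|\lesssim h^{1+c'}$ for some $c'>0$. So $F$ is $C^1$, and the support of $dF$ contains an interval. ∎

### 3.2. Total dimension at most one

*Proof of Theorem 1.3(ii).* The product $E=\prod K_i$ is Ahlfors regular of dimension $\sum d_i$, so only the case $\sum d_i=1$ needs an argument.

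In each horseshoe fix a loop $r_*$, let $y_*=y_*r_*$, and put $K_i^*=k_{y_*}(\Omega)$. The set $\prod K_i^*$ has finite length and null coordinate projections, so it is purely unrectifiable. By the Besicovitch–Federer projection theorem [Ma], there are $s_i>0$ such that all the sums $\sum\pm s_iK_i^*$ are null.

For any $\delta>0$, the non-lattice property gives loops $r_1,\dots,r_k$ whose exponents $\chi$ generate a $\delta$-dense group. (Orbits that avoid $\mathcal R$ are handled by loops that follow them for a long time.) For $v=r_1^{n_1}\cdots r_k^{n_k}r_*^{n_*}$, as all exponents tend to infinity,
$$yv\to y_*,\qquad\log|\rho(y,v)|=-\sum n_l\chi(r_l)-n_*\chi(r_*)+c(y)+o(1),$$
with $c(y)$ bounded. So the sizes of subcylinders can be prescribed up to a factor close to $1$.

Fix $\epsilon>0$. It follows that every small ball centred on $E$ contains a product of cylinders $\prod C_i$, of relative size at least $c(\epsilon)>0$, which after translation and rescaling is very close to some $\prod\pm s_iK_i^*$. Lebesgue measure is upper semicontinuous on compact sets, so we can arrange $|\sum C_i|\le\epsilon\mathcal H^1(\prod C_i)$. By exhaustion, disjoint products of this kind cover $\mathcal H^1$-almost all of $E$. Thus $|\sum K_i|\le\epsilon\mathcal H^1(E)$. ∎

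## 4. The Sturm Hamiltonian and its trace map

### 4.1. The structure of the spectrum

Let $\alpha=[a_1,a_2,\dots]\in\mathcal{EP}$. The transfer matrices are given by
$$M_{-1}=\begin{pmatrix}1&-\lambda\\0&1\end{pmatrix},\qquad M_0=\begin{pmatrix}E&-1\\1&0\end{pmatrix},\qquad M_{n+1}=M_{n-1}M_n^{a_{n+1}}.$$
The triples $(\operatorname{tr}M_n,\operatorname{tr}M_{n-1},\operatorname{tr}M_nM_{n-1})$ lie on the surface
$$\mathcal S_\lambda=\{X^2+Y^2+Z^2-XYZ=4+\lambda^2\}.$$
Changes of generators give an action of $GL_2(\mathbb Z)$ on $\mathcal S_\lambda$ by polynomial automorphisms. The subgroup $SL_2(\mathbb Z)$ preserves $\omega=dX\wedge dY/(XY-2Z)$.

Let $c_\lambda(E)$ be the triple at the start of the periodic part of the expansion, and let $f$ advance it by two periods. Then $f$ corresponds to a matrix $A\in SL_2(\mathbb Z)$ with eigenvalues $\mathfrak d^{\pm1}$, $\mathfrak d>1$. Let $\mathcal K^+$ be the set of complex points of $\mathcal S_\lambda$ with bounded forward orbit.

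**Proposition 4.1** ([BIST, Ca]). *Let $\lambda>0$.*

*(i) For $E\in\mathbb C$, we have $c_\lambda(E)\in\mathcal K^+$ if and only if $E\in\Sigma_{\alpha,\lambda}$.*

*(ii) The complex points with bounded two-sided orbit are all real. They form a mixing horseshoe $\Lambda_\lambda$ of entropy $\log\mathfrak d$, which moves by hyperbolic continuation in $\lambda$. Its complex stable set is $\mathcal K^+$.*

*(iii) The Green function $G=\lim\mathfrak d^{-n}\log^+\|f^n\|$ is continuous and vanishes exactly on $\mathcal K^+$. Off $\mathcal K^+$ it is pluriharmonic and has no critical points.*

The last assertion holds because escaping orbits converge to a point at infinity where $f$ is conjugate to a monomial map. There $G$ is a nonzero linear combination of the logarithms of the moduli of the coordinates [Ca].

A stable leaf that is accumulated by other leaves from one side only belongs to one of finitely many periodic points [PT]. We call these *boundary points*. For such a point $p$, orient $\gamma_p$ so that $K_p:=\gamma_p^{-1}(\Lambda_\lambda)\subset[0,\infty)$. The set $K_p$ is invariant under a nontrivial dilation.

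**Lemma 4.2.** *Apart from finitely many points, $\Sigma_{\alpha,\lambda}$ is locally a slice of $\Lambda_\lambda$. At each endpoint of a gap, $c_\lambda$ crosses the stable manifold of a boundary point transversally.*

*Proof.* The argument follows [BLS]. After iterating, we may assume that $c_\lambda(\Sigma_{\alpha,\lambda})\subset W^s_{loc}(\Lambda_\lambda)$. Suppose $c_\lambda$ meets a leaf with multiplicity $m$ at $E_0$. By Proposition 4.1(i), $m$ is finite.

Choose coordinates in which this leaf is $\{x=0\}$. Nearby complex leaves are graphs $x=\phi(y)$, with $\phi$ small and nowhere zero. Harnack's inequality gives $|\phi'/\phi|\lesssim\log(1/|\phi(0)|)$. By Rouché's theorem, such a leaf meets $c_\lambda$ near $E_0$ in $m$ simple points, with $E-E_0$ asymptotic to the $m$-th roots of $\mathrm{const}\cdot\phi(0)$.

All these points are real. So $m\le2$, and if $m=2$ the spectrum accumulates at $E_0$ from both sides. Tangencies are therefore isolated and do not occur at gap endpoints. ∎

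### 4.2. The twist

**Lemma 4.3.** *$\Lambda_\lambda$ is twisted for all $\lambda$ outside a discrete set $\mathcal E_\alpha\subset(0,\infty)$.*

*Proof.* We compute $\tau$ to first order in $\lambda^2$. For a pair of generators $(g,h)$, use the coordinates
$$\operatorname{tr}g=2\cos\theta,\qquad\operatorname{tr}g^nh=2\Big(1+\frac{\lambda^2}{4\sin^2\theta}\Big)^{1/2}\cos(\phi+n\theta),$$
in which $\omega=d\theta\wedge d\phi$. Replacing $h$ by $g^nh^{\pm1}$ acts linearly. Exchanging $g$ and $h$ gives the new coordinates
$$\Big(\phi-\frac{\lambda^2}8\frac{\cot\phi}{\sin^2\theta},\ \ \theta+\frac{\lambda^2}8\frac{\cot\theta}{\sin^2\phi}\Big)+O(\lambda^4).$$
Up to $O(\lambda^4)$, this is the linear exchange composed with the time-$\lambda^2/8$ map of the Hamiltonian $\cot\theta\cot\phi$.

At $\lambda=0$, the map $f$ is induced by $A$ on $\mathbb R^2/(2\pi\mathbb Z)^2$. Take coordinates with $A(u,v)=(\mathfrak du,v/\mathfrak d)$. Consider the integer linear forms with positive coefficients in $u$ and $v$. Let $\theta_j=\xi_ju+\xi_j'v$ be the consecutive ones on the boundary of their convex hull. Consecutive forms are lattice bases of equal orientation, $\theta_{j-1}+\theta_{j+1}\in\mathbb Z\theta_j$, and $\theta_{j+k}=\theta_j\circ A$ for some $k$.

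Let $p$ have period $n$, with all $\sin\theta_j(p)\ne0$. Near $p$, the map $f^n$ is, up to $O(\lambda^4)$, the linear map composed with the time-$\lambda^2/8$ map of
$$H_n=\sum_{0\le j<kn}\cot\theta_j\cot\theta_{j+1}.$$
All nonlinear terms are $O(\lambda^2)$, so only the resonant one affects $\tau$ at this order. Hence the continuation of $p$ satisfies
$$\tau=c\,\lambda^2\,\partial_u^2\partial_v^2H_n(p)+O(\lambda^4),$$
where $c\ne0$ does not depend on $p$.

Choose a vector of $(2\pi\mathbb Z)^2$ with coordinates $(u_0,-v_0)$, where $u_0,v_0>0$. The point
$$p_n=\Big(\frac{u_0}{\mathfrak d^n-1},\frac{v_0}{1-\mathfrak d^{-n}}\Big)$$
has period $n$. The numbers $\xi_ju_0/\pi$ and $-\xi_j'v_0/\pi$ are Galois conjugates of opposite sign, so they are irrational. For large $n$, it follows that $|\sin\theta_j(p_n)|\asymp\theta_j(p_n)\asymp|A^ip_n|$ for $0\le j\le kn$, where $i=\lfloor j/k\rfloor$.

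The operator $\partial_u^2\partial_v^2$ is $A$-invariant. So replacing each $\cot\theta_j$ by $1/\theta_j$ changes $\partial_u^2\partial_v^2H_n(p_n)$ by $O(\sum_i|A^ip_n|^{-4})=O(\mathfrak d^{2n})$. The new sum telescopes, as in the Eisenstein cocycle [Sc]:
$$\sum_{0\le j<kn}\frac1{\theta_j\theta_{j+1}}=\frac{c_1(\mathfrak d^n-\mathfrak d^{-n})}{\theta_0\theta_{kn}},\qquad c_1\ne0.$$
Applying $\partial_u^2\partial_v^2$ at $p_n$ gives a quantity of modulus $\asymp(uv)^{-3}\asymp\mathfrak d^{3n}$. On the other hand, $\chi(p_n)=n\log\mathfrak d$ at $\lambda=0$.

So for suitable $n$ and $n'$, the continuations of $p_n$ and $p_{n'}$ have different ratios $\tau/\chi$ for small $\lambda>0$. These ratios are analytic on $(0,\infty)$, so they agree only on a discrete set. ∎

### 4.3. The non-lattice property

Since $\lambda_c$ might belong to $\mathcal E_\alpha$, we need the next statement for every coupling.

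**Lemma 4.4.** *$\Lambda_\lambda$ is non-lattice for every $\lambda>0$.*

*Proof.* Suppose all $\chi$ lie in $c\mathbb Z$. Let $p$ be a boundary point. After replacing $f$ and $\mathfrak d$ by a power, $p$ is fixed with multiplier $\mu>1$.

We first show that $\mu>\mathfrak d^2$; compare [BS]. The curve $\gamma_p$ is entire, and $G(\gamma_p(\zeta^2))$ is positive and harmonic in the upper half-plane. So its boundary values are integrable against $dt/(1+t^2)$. They are not identically zero, and they are multiplied by $\mathfrak d$ under $t\mapsto\sqrt\mu\,t$. Therefore $\mathfrak d<\sqrt\mu$.

Use the coordinates (2.1) at $p$. Let $K=\{x:(x,0)\in\Lambda_\lambda\}$, and let $(V(x),1)$ span the $C^1$ extension of $E^s$ at $(x,0)$.

**Claim 1.** *We have $\tau(p)=0$, and $V'(x)=2c'x$ on $K$ near $0$ for some constant $c'$.*

$\lhd$ By Livšic's theorem, $\log|\mu_1|$ is a Hölder coboundary modulo $c\mathbb Z$. Let $H$ be the stable holonomy from $W^u(p)$ to a nearby leaf, written in affine parameters. The number $\log(H'(x)/H'(0))$ is the alternating two-sided sum of $\log|\mu_1|$ over the orbits of the four corners. It is small and lies in $c\mathbb Z$, so it vanishes.

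Take the leaf through $(0,\eta)$, where $\eta=y_0\mu^{-n}$, $y_0\neq0$ and $(0,y_0)\in\Lambda_\lambda$. By (2.1), it has an affine parametrization
$$s\mapsto\big(s+\eta(c'+n\tau)s^2,\ \eta\big)+o(\eta)\quad\text{in }C^1.$$
Thus $H'(x)=1+\eta\big(V'(x)-2(c'+n\tau)x\big)+o(\eta)$. Letting $n\to\infty$ gives $\tau=0$ and $V'(x)=V'(0)+2c'x$. Since $\tau=0$, we have $V(\mu x)=\mu^2V(x)$ on $K$, so $V'(0)=0$. $\rhd$

Let $g_1$ and $g_2$ be the complex derivatives $\partial_xG$ and $\partial_yG$ at $(x,0)$. They are holomorphic off $K$. The invariant line field $\ker\partial G$ has slope $W=-g_2/g_1$. The function
$$\Psi=(W'-2c'x)g_1^2=g_2g_1'-g_2'g_1-2c'xg_1^2$$
is holomorphic off $K$ and satisfies $\Psi(\mu x)=(\mathfrak d^2/\mu)\Psi(x)$.

**Claim 2.** *$\Psi$ extends holomorphically across $K$.*

$\lhd$ By compactness, the unstable fibres of the rectangles can be enclosed, in their complex leaves, by small contours of bounded length that stay a definite distance from $\mathcal K^+$. Pulling these back by $f^m$, we enclose $K$ by $O(\mathfrak d^m)$ contours. The one around $x_0\in K$ has length $\lesssim1/\mu_m$, where $\mu_m$ is the expansion at $x_0$.

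Apply (2.3) to both $W$ and $V$. The bounds (2.4) also hold on small complex discs. On the contour we obtain
$$|W'-V'(x_0)|\lesssim(m+|\tilde W'|)/\mu_m,\qquad|g_1|\asymp\mathfrak d^{-m}\mu_m|\tilde g_1|,$$
where tildes denote the corresponding functions on the image contour. There $\tilde g_1$ and $\tilde W'\tilde g_1^2$ are bounded. With Claim 1, this gives $|\Psi|\lesssim m\,\mathfrak d^{-2m}\mu_m$. So the integral of $|\Psi|$ over all the contours is $O(m\mathfrak d^{-m})$, and Cauchy's formula proves the claim. $\rhd$

Since $\mathfrak d^2/\mu<1$, the functional equation forces $\Psi=0$. Then $W$ is a polynomial and $g_2=-Wg_1$. In a bounded gap of $K$, the function $G(x,0)$ has a positive maximum. There $g_1=0$, because $G$ is symmetric under complex conjugation. Hence $g_2=0$ there as well, which contradicts Proposition 4.1(iii). ∎

## 5. Proofs of Theorems 1.1 and 1.2

### 5.1. Proof of Theorem 1.2

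By Lemma 4.2, each summand is a countable union of slices and a finite set, and each of its nonempty open pieces contains a slice. So (i) follows from Theorem 1.3(i) and Lemma 4.3. In case (ii), Theorem 1.3(ii) and Lemma 4.4 show that $\Sigma$ is null. It is also perfect, so it is a Cantor set. ∎

### 5.2. Sums of gap edges

For every $\lambda>0$, the integrated density of states takes on the gaps exactly the values $\{k\alpha\}$, $k\in\mathbb Z$, and $1$ [BBL]; see [DGY] for the golden mean. Let $E_k(\lambda)$ be the right endpoint of the gap with label $\{k\alpha\}$. By Lemma 4.2, the implicit function theorem and structural stability, $E_k$ is analytic on $(0,\infty)$.

**Lemma 5.1.** *For $\lambda$ outside a countable set, the number $E_{k_1}(\lambda)+\dots+E_{k_N}(\lambda)$ determines $(k_1,\dots,k_N)$ up to order. The same holds for left endpoints.*

*Proof.* We first show that, for $k\ne0$ and $\lambda\to0$,
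$$E_k(\lambda)=-2\cos\pi\{k\alpha\}+\lambda(\alpha+w_k)+o(\lambda),\qquad w_k=\frac{|\sin\pi k\alpha|}{\pi|k|}.\tag{5.1}$$
Put $\phi=\pi(1-\{k\alpha\})$ and $E=2\cos\phi+\lambda x$, and let $\lambda v_n$ be the potential. Write a real solution as $(\psi_n,\psi_{n-1})=2\operatorname{Re}\big(z_ne^{in\phi},z_ne^{i(n-1)\phi}\big)$. Then
$$z_{n+1}-z_n=\frac{\lambda(x-v_n)}{2i\sin\phi}\big(z_n+\bar z_ne^{2\pi ink\alpha}\big).$$

The averages of $v_n$ and of $v_ne^{2\pi ink\alpha}$ converge, uniformly in the starting index, to $\alpha$ and to a number of modulus $w_k$. So over every block of $\lfloor1/\lambda\rfloor$ steps, $\sigma=\arg z_n$ follows, up to $o(1)$, the time-one map of
$$\dot\sigma=-\frac{x-\alpha-w_k\cos(2\sigma-\sigma_0)}{2\sin\phi}.$$
If $|x-\alpha|<w_k$, this equation has a trapping interval. For small $\lambda$ the rotation number is then exactly $\phi$, and the integrated density of states is $\{k\alpha\}$. If $|x-\alpha|>w_k$, then $\sigma$ drifts and the rotation number differs from $\phi$. This proves (5.1). Left endpoints have $-w_k$ in place of $w_k$.

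By the Gelfond–Schneider theorem, $e^{i\pi\alpha}$ is transcendental. So each of the families $(\cos\pi k\alpha)_{k\ge0}$ and $(w_k)_{k\ge1}$ is linearly independent over $\mathbb Q$. Let $n_k$ be the multiplicity of $k$ among the $k_i$. The limit of $\sum E_{k_i}$ at $\lambda=0$ determines $n_0$ and all $n_k-n_{-k}$. After subtracting $n_0E_0$, the first-order term determines all $n_k+n_{-k}$. Distinct multisets therefore give distinct analytic functions, and any two of these agree on a countable set. ∎

### 5.3. Proof of Theorem 1.1

**Claim.** *For $\lambda$ close to $\lambda_c$, no sum $\sum_{i=1}^Ns_iK_{p_i}$, with $s_i>0$ and $p_i$ boundary points, contains $[0,1]$.*

$\lhd$ By dilation invariance, the $s_i$ can be taken in a compact subset of $(0,\infty)$. Since $K_{p_i}\subset[0,\infty)$, only bounded parts of these sets matter, and those vary upper semicontinuously with $\lambda$. If the claim failed, such a sum would contain $[0,1]$ at $\lambda=\lambda_c$. This contradicts Theorem 1.3(ii) and Lemma 4.4. $\rhd$

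Let $\lambda<\lambda_c$ be as in the Claim, outside $\mathcal E_\alpha$ and outside the exceptional set of Lemma 5.1. Then $ND(\alpha,\lambda)>1$, so $\Sigma^{(N)}_{\alpha,\lambda}$ is the closure of its interior by Theorem 1.2.

Let $t$ be the right endpoint of one of its gaps. In any representation $t=\sum x_i$ with $x_i\in\Sigma_{\alpha,\lambda}$, each $x_i$ is the right endpoint of a gap. By Lemma 5.1, the representation is unique up to order. By compactness, $\Sigma^{(N)}_{\alpha,\lambda}$ coincides near $t$ with the sum of small neighbourhoods of the $x_i$ in $\Sigma_{\alpha,\lambda}$.

By Lemma 4.2, these neighbourhoods are $C^{1+}$ images of neighbourhoods of $0$ in sets $K_{p_i}$. If the sum contained an interval $[t,t+\delta]$, a limit of blow-ups at $t$ would contradict the Claim. So $t$ is a limit of gaps. Left endpoints are treated in the same way. ∎

## 6. Proof of Proposition 3.1

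Write $\beta=\beta_I$ and $d=d_I$. Let $\psi$ be a Schwartz function with Fourier support in $\{1/2\le|\xi|\le2\}$. We shall find $c'>0$ such that, uniformly in $z$,
$$\Big|\int\psi(\Xi\Phi_z)\,d\mathfrak m\Big|\lesssim\Xi^{-\beta-c'}.\tag{6.1}$$
The Littlewood–Paley piece of the law of $\Phi_z$ at frequency $\Xi$ is then $O(\Xi^{1-\beta-c'})$ in sup norm. Summing gives $\beta\ge\min(1,\beta+c')$. Hence $\beta=1$, and the densities are uniformly Hölder.

We choose small constants $c,\kappa>0$ depending on $\vartheta$ and $N$, then a large $L$, and finally let $\Xi\to\infty$. Implied constants may depend on the alphabets and on $c$. Put
$$R_n=\Xi e^{-nL},\qquad\delta=\Xi^{-\kappa/10},\qquad n_1=\max\{n:R_n\ge\Xi^\kappa\}.$$

Children are always taken at scale $e^{-L}$. A configuration is *near* if $|t|\le N+1$. Otherwise $|\Phi_z|\ge1$, so we may assume that $z$ is near. Let $\bar u$ be the orthogonal projection of $u$ to $\Pi_0=\{\sum u_i=0\}$. We use it to identify each hyperplane $\Pi_z=\{t+\sum u_i=0\}$ with $\Pi_0$. Let $\mathbb B$ be the ball of radius $2N$ about the origin of $\Pi_0$.

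### 6.1. Merging configurations

Fix a level $1\le n\le n_1$ and write $R=R_n$. For near configurations $p,q$, put $\eta_i=y_i(p)-y_i(q)$ and
$$\Phi_{pq}(u)=t(p)+\sum\rho_i(p)P_{y_i(p)y_i(q)}\big(u_i/\rho_i(q)\big),\qquad Q_{pq}=R\,\Phi_{pq}|_{\Pi_q}.$$
Say that $p$ is *close* to $q$ if $R|\eta_i|\le1$ and $|\rho_i(p)/\rho_i(q)-1|\le\delta$ for all $i$, and the quadratic polynomial $Q_{pq}$ has coefficients of modulus at most $1$. In that case define, on $\Pi_q$,
$$h_{pq}(u)=Q_{pq}(u)+R\sum\rho_i(q)\eta_iV_{y_i(q)}\big(u_i/\rho_i(q)\big).$$
This function is bounded in $C^{2-c}(\mathbb B)$. The gradient of $\Phi_{pq}-\Phi_{qq}$ is $O(\delta)$, so Lemma 2.2(iii) gives
$$R\Phi_p=R\Phi_q+h_{pq}(\bar u^q)+O\big(\delta(1+R|\Phi_q|)\big),\qquad u^p=u^q+O(\delta).\tag{6.2}$$

We now build a graph whose only vertex of level $0$ is $z$. A *packet* of level $n$ is a pair $(q,r)$, where $q$ is a vertex of level $n-1$ and $qr$ is a near child. We use the same letter for a packet and for its configuration $qr$. Go through the packets in any order. A packet that is close to an existing vertex of level $n$ joins the *cluster* of one such vertex. Any other packet becomes a new vertex and belongs to its own cluster.

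A path $\pi=(q_0,r_1,q_1,\dots,r_n,q_n)$ has weight $\mathfrak m(\pi)=\prod\mathfrak m(r_l)$. Distinct paths of length $n$ give disjoint cylinders. By (6.2), $|\Phi_z|\lesssim e^{-nL}$ on each of them. Hence
$$\sum_{|\pi|=n}\mathfrak m(\pi)\le M(Ce^{-nL}).\tag{6.3}$$

For two packets $p,p'$ in the cluster of $q$, write
$$h_{pq}-h_{p'q}=Q_0+Q_1+Q_2+\sum\epsilon_iV_{y_i}(u_i/\rho_i),$$
where $Q_l$ is homogeneous of degree $l$ on $\Pi_0$, and $\rho_i,y_i$ belong to $q$. Put $c_i=\epsilon_ie(y_i)/\rho_i^2$ and $Y_*=\max|c_i|$. Call $p$ and $p'$ *alike* if
$$Y_*\le e^{-(2-3c)L},\qquad\|Q_2\|\le e^{-(2-4c)L},\qquad\|Q_1\|\le e^{-(1-c)L}.\tag{6.4}$$

**Lemma 6.1.** *There is $C_1=C_1(N)$ such that a cluster has at most $e^{C_1L}$ packets, of which at most $e^{C_1cL}$ are alike to a given one. There are at most $\Xi^{C_1\kappa}$ vertices of level $n_1$.*

*Proof.* Configurations whose parameters agree within $R^{-3}$ are close to each other. This gives the last statement.

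Fix the cluster of $q$. Sort its packets $p$ into boxes according to $R\eta_i$, the ratios $\rho_i(p)/\rho_i(q)$, and the coefficients of $Q_{pq}$ of degree $l$. Use sides $L^{-2}e^{-2L}$, $L^{-2}\delta$ and $L^{-2}e^{-lL}$ respectively. The numbers of boxes obey bounds of the stated form. By bounded overlap in $Y$, only $O(1)$ tuples $r$ occur in the cluster. So it suffices to show that, if $p=q_0r$ and $p'=q_0'r$ lie in one box, then $q_0$ and $q_0'$ are close to each other. By construction this forces $q_0=q_0'$.

By (2.2), the stable coordinates of $q_0$ and $q_0'$ differ by $O(L^{-2}/R_{n-1})$. By Lemma 2.2(iii), the ratios of their $\rho_i$ are $1+O(\delta/L^2)$. It remains to bound $Q_{q_0'q_0}$.

Let $\mathcal P(u)_i=\rho_i(p)P_{y_i(p)y_i(q)}(u_i/\rho_i(q))$, so that $\mathcal P=\mathrm{id}+O(\delta)$. The interpolating polynomials compose up to an error $O(R^{-1.1})$. Thus
$$\Phi_{p'q}-\Phi_{pq}=(\Phi_{p'p}-\Phi_{pp})\circ\mathcal P+O(R^{-1.1}).$$
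The function $\Phi_{p'p}-\Phi_{pp}$ has gradient $O(\delta)$, and $\mathcal P$ maps bounded parts of $\Pi_q$ to within $O(1/R)$ of $\Pi_p$. Therefore $Q_{p'p}=Q_{p'q}-Q_{pq}+O(\delta)$, and its coefficients of degree $l$ are $O(L^{-2}e^{-lL})$. In the coordinates of the parent $q_0$, its coefficients are $O(L^{-2})$.

In those coordinates, $Q_{p'p}$ is given by the same formula as $Q_{q_0'q_0}$, except that the interpolation uses the points $r_iw^l$ instead of $w^l$. These points are at mutual distance $\asymp e^{-L}$. By Lemma 2.2(i) and (iii), the two interpolants differ by $O(L)$ times the difference of the stable coordinates. Hence $Q_{q_0'q_0}=O(1/L)$. ∎

### 6.2. Amplitudes and cancellation

Fix $\xi$ with $1/2\le|\xi|\le2$. We define amplitudes $F$ on $\mathbb B$ and majorants $A$, starting from $F_z=A(z)=1$.

For a packet $p=(q,r)$, write $\bar u^q(rw)=v_p+e^{-L}\bar u^p(w)$ and put
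$$F_p(v)=\mathfrak m(r)F_q(v_p+e^{-L}v).$$
Let $\zeta=e^{-(C_1+11)L}$. Call $p$ *damped* if $|F_p|\le(1-\zeta)\mathfrak m(r)A(q)$ on $\mathbb B$. In that case, let $A(p)$ be this bound. Otherwise let $A(p)=\mathfrak m(r)A(q)$. For a vertex $q$, sum over its cluster:
$$F_q=\sum_pF_pe^{i\xi h_{pq}},\qquad A(q)=\sum_pA(p).$$
For large $L$, induction gives $|F_q|\le A(q)$ and $\|\nabla F_q\|_{C^{1-c}}\le CA(q)$, with $C$ independent of $L$. It also gives
$$|F_p|\le A(p),\qquad|\nabla F_p|\lesssim e^{-L}A(p),\qquad[\nabla F_p]_{1-c}\lesssim e^{-(2-c)L}A(p).\tag{6.5}$$

A packet in the cluster of $q$ is *heavy* if $A(p)\ge e^{-(C_1+1)L}A(q)$. A vertex is *noisy* if its cluster contains two heavy packets that are not alike.

**Lemma 6.2.** *A noisy vertex $q$ has at most $e^{5\vartheta L}$ undamped near children.*

*Proof.* Let $E$ be the range of $u^q$.

**Claim.** *There is an integer $b$ with the following property. For every cube of side $s\le1$ and every hyperplane $\Pi'$ of $\Pi_q$, the points of the cube within $s/b$ of both $E$ and $\Pi'$ meet at most $b^{3\vartheta}$ subcubes of side $s/b$. If $|I|=2$, then $b$ depends only on $\varepsilon$.*

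$\lhd$ If $|I|=2$, then $\Pi'$ is a point and the claim is clear. In general, $\Pi'$ is cut out of $\Pi_q$ by an equation $\sum a_iu_i=t'$ with $\min a_i=0$ and $\max a_i=1$. Take $1=b_0\ll b_1\ll\dots\ll b_N\ll b$. For some $l$, no $a_i$ lies in $[1/b_{l+1},1/b_l)$. The set $I_1=\{i:a_i\ge1/b_l\}$ is nonempty and proper.

In a ball of radius $s'$, the set $E$ is covered by $O(1)$ rescaled products. Thinness of $I_1$ and the second equation leave $O(b_{l+1}^\vartheta)$ choices for $(u_i)_{i\in I_1}$ at resolution $s'/b_{l+1}$. Thinness of $I\setminus I_1$ and the equation of $\Pi_q$ then leave $O(b_{l+1}^\vartheta)$ choices for the other coordinates. Iterating from $s$ down to $s/b$ proves the claim. $\rhd$

*Step 1: reduction to a level set.* Let $p,p'$ be heavy and not alike. Each undamped child $r$ gives a point $u_r\in\Pi_q$, within $O(e^{-L})$ of the corresponding piece of $E$, where $|F_q|>(1-\zeta)A(q)$. At such a point, $F_pe^{i\xi h_{pq}}/A(p)$ is within $O(e^{-5L})$ of $F_q/|F_q|$, and the same holds for $p'$.

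If there is such a child, (6.5) gives $|F_p|\ge A(p)/2$ on $\mathbb B$, and likewise for $p'$. So the function
$$\Theta=\xi(h_{pq}-h_{p'q})+\arg F_p-\arg F_{p'}$$
is well defined, has bounded oscillation, and is within $O(e^{-5L})$ of $2\pi\mathbb Z$ at every $u_r$.

Split the points $u_r$ into $O(L)$ classes, according to the multiple of $2\pi$ and the dyadic size $g$ of $|\nabla\Theta|$. All gradients below $e^{-3L}$ are assigned $g=e^{-3L}$. Fix one class $X$.

*Step 2: the Hessian.* Put $Z=\max(Y_*,e^{-(2-3c)L})$ and $Z'=\max(Z,\|Q_2\|)$. Let $u_0\in X$, and let $w$ belong to the cylinder of its child. Let $s=e^{-j}$ with $C\le j\le L-C$. For $u\in\Pi_q$ with $|u-u_0|\le\sqrt Ns$, Lemma 2.2(ii) and (6.5) give
$$|\nabla\Theta(u)-\nabla\Theta(u_0)-\xi H_j(u-u_0)|\le M_0Zs,\tag{6.6}$$
where
$$H_j=D^2Q_2+\operatorname{diag}\big(c_iS_i(w_i,j+\log|\rho_i|)\big)\big|_{\Pi_0}.$$
Indeed, the arguments of $F_p$ and $F_{p'}$ contribute $O(e^{-(2-2c)L}s)$, which is $o(Zs)$. Consequently, **$M_0$ depends only on the horseshoes and $N$, and not on the alphabets**. Note also that $\|H_j\|\lesssim LZ'$.

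Call $j$ *degenerate* if $\|H_j\|<8bM_0Z$. Suppose first that the first inequality in (6.4) fails, so that $Z=Y_*$.

- If $|I|=2$, then $\|H_j\|=\frac12|c_0+c_1S_1+c_2S_2|$ for a constant $c_0$. We fix the parameters of Lemma 2.3 to be this $b$ and $T=16bM_0$, both of which are independent of the alphabets. By Lemma 2.3(iii), a proportion at most $\varepsilon/N+o(1)$ of the scales $j\in\mathbb N\log b$ in our range is degenerate.
- If $|I|\ge3$, choose $i$ with $|c_i|=Y_*$, and two other indices $i',i''$. On the vectors $e_i-e_{i'}$ and $e_i-e_{i''}$, the bilinear form $H_j$ takes the value $c_0+c_iS_i$. By Lemma 2.3(ii), only $O(1)$ scales are degenerate.

If the first inequality in (6.4) holds and the second fails, then $\|H_j\|\asymp Z'$ and no scale is degenerate. In each of these cases, nondegenerate scales satisfy $\|H_j\|\gtrsim L^{-3/2}Z'$. To see this, distinguish whether or not $\|Q_2\|\ge L^{3/2}Z$.

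*Step 3: counting.* Call a $b$-adic cube of side $s$ *flat* if its points of $X$ lie within $s/b$ of a hyperplane of $\Pi_q$. Consider the cube containing $u_0$.

If $L^2Z's\le g$, then for every $u\in X$ in the cube,
$$|\nabla\Theta(u_0)\cdot(u-u_0)|\lesssim e^{-5L}+LZ's^2\lesssim gs/L.$$
So the cube is flat. This covers all scales when only the third inequality in (6.4) fails, because then $g\ge e^{-L}$.

If $g\le Z's/L^2$ and $j$ is nondegenerate, then (6.6) gives $|H_j(u-u_0)|\le\|H_j\|s/b$. So the cube is again flat.

Only $O(\log L)$ scales lie between these two ranges. Thus, among the cubes of side at least $e^{-L}$ containing a given point of $X$, a proportion at most $\varepsilon/N+o(1)$ are not flat. By the Claim, $X$ meets at most $b^{3\vartheta}$ subcubes of a flat cube. It meets at most $b^N$ subcubes of any other. Hence $X$ meets at most $e^{(4\vartheta+o(1))L}$ cubes of side $e^{-L}$. By bounded overlap, each of these accounts for $O(1)$ children. Summing over the classes proves the lemma. ∎

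### 6.3. Conclusion

**Lemma 6.3.** *There is $c''>0$ such that, for large $\Xi$, the vertices of level $n_1$ satisfy $\sum_qA(q)\le e^{-(\beta+c'')Ln_1}$.*

*Proof.* The sum equals $\sum_\pi\mathfrak m(\pi)(1-\zeta)^{\#\{\text{damped steps of }\pi\}}$. Normalize it to a probability on paths. Given the vertex $q_n$, the preceding packet is $p$ with probability $A(p)/A(q_n)$. By Lemma 6.1, this packet fails to be heavy with probability at most $e^{-L}$. So the paths with at most $cn_1$ non-heavy packets carry at least half of the sum. We cover these paths by three classes.

*Paths with at least $cn_1$ damped steps.* By (6.3), they contribute at most $(1-\zeta)^{cn_1}e^{-(\beta-o(1))Ln_1}$. Here $o(1)\to0$ as $\Xi\to\infty$, with $L$ and $\zeta$ fixed.

*Paths with at least $cn_1$ undamped steps out of noisy vertices.* The near children of any vertex have total weight at most $M(Ce^{-L})\le e^{-(\beta-c\vartheta/2)L}$. By Lemma 6.2 and (3.1), the undamped children of a noisy vertex have total weight at most $Ce^{(5\vartheta-d+\varepsilon)L}\le e^{-(\beta+\vartheta)L}$. Summing over the positions of these steps, the class contributes at most $2^{n_1}e^{-(\beta+c\vartheta/2)Ln_1}$.

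*Paths with at most $2cn_1+1$ noisy vertices.* Count them backwards from the last vertex. At a vertex that is not noisy, there are at most $e^{C_1cL}$ heavy packets. So the number of these paths is at most
$$\Xi^{C_1\kappa}\,2^{n_1}e^{C_1cLn_1}e^{C_1L(3cn_1+1)}\le e^{\vartheta Ln_1}.$$
Each has weight at most $C^{n_1}e^{-(d-\varepsilon)Ln_1}$. The class therefore contributes at most $e^{-(\beta+\vartheta)Ln_1}$. ∎

We can now prove (6.1). Put $R=R_{n_1}$. For a path $\pi$ ending at $q$, let $h_\pi$ be the sum of the functions $h_{p_lq_l}$ along $\pi$, each composed with the subsequent maps $v\mapsto v_p+e^{-L}v$. Then $|h_\pi|\lesssim n_1$ and
$$F_q=\sum_{\pi\text{ ending at }q}\mathfrak m(\pi)e^{i\xi h_\pi}.$$
Iterating (6.2) gives
$$\Xi\Phi_z(r_1\cdots r_{n_1}w)=R\Phi_q(w)+h_\pi(\bar u^q(w))+O\big(\delta n_1(n_1+R|\Phi_q(w)|)\big).$$
In the same way, $\Xi|\Phi_z|\gtrsim\Xi^\kappa$ outside the cylinders of the paths.

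Let $W=\Xi^{c_*}$, with $c_*>0$ much smaller than $c''$ and $\kappa$. Since $\psi$ is Schwartz, we may restrict the integral in (6.1) to these cylinders and to $R|\Phi_q|\le W$. By Fourier inversion,
$$\Big|\sum_{\pi\text{ ending at }q}\mathfrak m(\pi)\psi(R\Phi_q+h_\pi)\Big|\lesssim\int|\hat\psi(\xi)|\,\|F_q\|_\infty\,d\xi.$$
Sum over $q$ and use Lemma 6.3 and (6.3). Up to a rapidly decaying error, the integral in (6.1) is at most
$$C\Big(e^{-(\beta+c'')Ln_1}+\delta n_1^2W\,M(Ce^{-Ln_1})\Big)M(W/R).$$
Since $M(s)\le s^{\beta-o(1)}$ and $Re^{Ln_1}=\Xi$, this is $O(\Xi^{-\beta-c'})$ for some $c'>0$. ∎

## Appendix A. Proof of Lemma 2.2(iii)

Let $z'\in W^s_{loc}(z)\cap\Lambda$ be at distance $s$ from $z$, and orient the two leaves coherently. We first show that, for every $\epsilon>0$,
$$\|\gamma_{z'}-\gamma_z\|_{C^3}\lesssim_\epsilon s^{1-\epsilon}\quad\text{on bounded intervals}.\tag{A.1}$$

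Put $\varrho_n=|\mu_{-n}(z)|$. As long as $s\le\varrho_n$, the local unstable leaves of $f^{-n}z$ and $f^{-n}z'$ are $O(s/\varrho_n)$ apart, because $f$ preserves area and $E^u$ is Lipschitz. The leaves are uniformly smooth. By interpolation, their arclength parametrizations are $O((s/\varrho_n)^{1-\epsilon})$-close in $C^3$.

At a point $x\in W^u_{loc}(z)$, the derivative of the affine parameter with respect to arclength is $\prod_{n\ge1}J(f^{-n}z)/J(f^{-n}x)$, where $J$ is the expansion along the leaf. The logarithm of the $n$-th factor is the integral of a smooth function of the 2-jet of the leaf over an arc of length $O(\varrho_n)$. For points at equal arclength from $z$ and $z'$, the integrands differ by $O((s/\varrho_n)^{1-\epsilon})$, and the lengths of the arcs have a relative difference of the same order. So the logarithms of the two products differ by at most
$$C\sum_{\varrho_n\ge s}\varrho_n(s/\varrho_n)^{1-\epsilon}+C\sum_{\varrho_n<s}\varrho_n\lesssim s^{1-\epsilon}.$$
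One more interpolation gives (A.1).

Now let $\eta=y'-y$ be small. Choose $m$ with $\varrho:=|\mu_{-m}(y)|\asymp|\eta|^{1/5}$. The points $z=f^{-m}y$ and $z'=f^{-m}y'$ are at distance $s\asymp|\eta|^{4/5}$. In the tubular coordinates defined by $\gamma_z$ and $\nu_z$, write $\gamma_{z'}(x)=(x+U(x),g(x))$. By (A.1), $U$ and $g$ are $O(s^{1-\epsilon})$ in $C^3$.

Let $V$ be the slope of $E^s$ along $\gamma_z$. In affine parameters, the holonomy from $\gamma_z$ to $\gamma_{z'}$ is
$$x\mapsto x-U(x)+g(x)V(x)+O(s^{2-2\epsilon}).$$
By the proof of Lemma 2.2(i), $V$ is affine up to $O(\varrho^2|\log\varrho|)$ for $|x|\lesssim\varrho$. In that range, the holonomy therefore equals
$$x+P(x)+g(0)V(x)+O\big(s^{1-2\epsilon}\varrho^3+s^{2-2\epsilon}\big),$$
where $P$ is quadratic with coefficients $O(s^{1-\epsilon})$.

Apply $f^m$. Bounded distortion and area preservation give
$$\mu_m(z')/\mu_m(z)=1+O(s),\qquad g(0)/\mu_m(z)=e_0(y)\eta\,(1+O(s)).$$
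By (2.3), the term $g(0)V$ becomes $e_0(y)\eta\sum_{n\ge-m}v_n+O(|\eta|s\varrho^{-2})$, with the $v_n$ based at $y$. By (2.4), $e_0(y)\sum_{n\ge-m}v_n$ differs from $V_y$ on the slice by a quadratic with coefficients $O(\varrho^{-2})$ and an error $O(\varrho)$. Collecting the terms,
$$k_{y'}=k_y+\tilde P(k_y)+\eta V_y(k_y)+O(|\eta|^{6/5-2\epsilon}),$$
where $\tilde P$ is quadratic with coefficients $O(|\eta|^{3/5-\epsilon})$. Since $V_y$ vanishes at the three reference points, $\mathrm{id}+\tilde P$ agrees with $P_{y'y}$ up to the error term. Taking $\epsilon$ small proves (iii). ∎
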